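\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cY{\mathcal Y}
\newcommand\sT{\mathsf T}
\newcommand\To{\longrightarrow}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Der{Der}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\PGL{PGL}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{keythm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

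\title{Plane sextics and prime Fano fourfolds of K3 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
Three families of Fano fourfolds of Picard rank one are known to have a Hodge structure of K3 type. We construct a fourth, of degree 27, by smoothing a finite quotient of $\PP^2\times\PP^2$. Its very general Hodge structure does not come from a K3 surface, a cubic fourfold or a Gushel--Mukai fourfold.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $P=\PP^2$ be the complex projective plane, let $\zeta=e^{2\pi i/3}$, and let
$$A\cong(\Z/3)^2\ \subset\ \PGL_3$$
be generated by $\operatorname{diag}(1,\zeta,\zeta^2)$ and the cyclic permutation of the coordinates. On $Z=P\times P$ consider the automorphisms
\begin{equation}\label{action}
a\cdot(x,y)=(ax,a^{-1}y)\quad(a\in A),\qquad \tau(x,y)=(y,x).
\end{equation}
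They generate a group $G=A\rtimes\langle\tau\rangle$ of order 18. The quotient
$$Y_0:=Z/G$$
is a Gorenstein Fano fourfold of degree $486/18=27$, singular along the image of the diagonal. We will see that its first order deformations are the sextic forms on $P$, and that a general sextic smooths it. The middle cohomology of the smoothing has Hodge numbers
$$h^{3,1}\ \ h^{2,2}\ \ h^{1,3}\quad=\quad 1\ \ 33\ \ 1.$$

A smooth Fano fourfold is \emph{of K3 type} if $h^{3,1}=1$, and \emph{prime} if it has Picard rank one. Such fourfolds are of interest for their links with hyperk\"ahler manifolds and with rationality questions, and finding them is a standing problem; see the survey \cite{Fa}. To our knowledge only three prime families of K3 type have been found: cubic fourfolds, Gushel--Mukai fourfolds, and the fourfolds of type (c5) in K\"uchle's list of 1995 \cite{Ku}. Their anticanonical degrees are $243$, $160$ and $66$. Our main result is that these are not the only ones.

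\begin{keythm}\label{main}
There is a smooth Fano fourfold $Y$ of K3 type with $\Pic Y=\Z\cdot K_Y$ and $K_Y^4=27$.
\end{keythm}

Theorem \ref{precise} below is more precise. It says that $Y$ has 28 moduli, that its Hodge structure varies in at least 20 of them, and that for very general $Y$ this Hodge structure is not that of a K3 surface, a cubic fourfold or a Gushel--Mukai fourfold, even rationally. We expect that it is the Hodge structure of a Debarre--Voisin fourfold \cite{DV}. We do not prove this; see Remark \ref{DV}.

Most known prime Fano fourfolds were found by writing down equations: as weighted complete intersections, as zero loci in homogeneous spaces \cite{Ku,Fr}, in Gorenstein formats \cite{Qu}, or as sections of double covers of rank loci \cite{OR}. A large computer search among zero loci in products of flag varieties gave 64 families of K3 type \cite{BFMT}. None of them is prime, and in most cases the K3 structure was traced back to a cubic fourfold, a Gushel--Mukai fourfold or a K3 surface.

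We use deformation theory instead. The model is the degeneration of cubic fourfolds to the secant variety of the Veronese surface, which is $Z/\langle\tau\rangle$. Hassett \cite{Ha} showed that the limit Hodge structure there is governed by a K3 surface branched over a plane sextic. Dividing further by $A$ looks unpromising, because the elements of order 3 have isolated fixed points, and isolated quotient singularities of fourfolds are rigid. But for the action \eqref{action} each of these points is also fixed by an involution. (A similar phenomenon occurs for certain quotients of generalised Kummer fourfolds \cite{BGMM}.) The resulting singularity $\C^4/S_3$ is cut out by Pfaffians, so it is unobstructed and can be smoothed.

We construct $Y$ in Sections \ref{deformations} and \ref{smoothing}, and study its cohomology in Sections \ref{numbers} and \ref{transcendental}.

\section{Geometric setup and statement of theorem}

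Every $a\ne1$ in $A$ has three fixed points on $P$, and acts on their tangent spaces with eigenvalues $\zeta,\zeta^2$. The group $A$ permutes these three points transitively. The four subgroups of order 3 therefore give a set $\Pi\subset P$ of 12 points. Write
$$\nu\colon P\To Y_0$$
for the map induced by the diagonal, and $\Sigma$ for its image.

\begin{lem}\label{stabilisers}
The map $\nu$ is injective, and $\Sigma$ is the singular locus of $Y_0$. At a point $\nu(x)$ with $x\notin\Pi$ the singularity is $A_1\times\C^2$. For $x\in\Pi$ it is $\C^4/S_3$, where $\C^4$ is two copies of the standard representation.
\end{lem}
\begin{proof}
The nine elements of $G\setminus A$ are conjugate to $\tau$. Suppose that $(x,y)$ is fixed by $1\ne a\in A$. Then $x\in\Pi$ and $y=b^2x$ for some $b\in A$, so $b\cdot(x,y)$ is on the diagonal. Thus every point with nontrivial stabiliser is equivalent to some $(x,x)$. The stabiliser of $(x,x)$ is $\langle\tau\rangle$ if $x\notin\Pi$, and is $\langle a,\tau\rangle\cong S_3$ if $ax=x$ with $a\neq1$. In the second case $a$ fixes no nonzero tangent vector, which determines the representation. Finally, if $(ax,a^{-1}x)$ is on the diagonal then $a^2x=x$, so $ax=x$.
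\end{proof}

We regard $\Pi$ as a subset of $Y_0$ as well. The stabilisers act with determinant 1, so $Y_0$ is Gorenstein and $K_{Y_0}$ pulls back to $K_Z$. In terms of the hyperplane classes $h_1,h_2$ on $Z$,
\begin{equation}\label{cohomology}
H^2(Y_0,\Q)=\langle h_1+h_2\rangle,\qquad H^4(Y_0,\Q)=\langle (h_1+h_2)^2,\,\alpha\rangle,\qquad \alpha:=(h_1-h_2)^2,
\end{equation}
and there is no odd rational cohomology.

The space of cubics $H^0(P,-K_P)$ contains the trivial character of $A$ twice, and every other character once. Hence $H^0(Z,-K_Z)^A$ has dimension $4+8$, and its $\tau$-invariant part has dimension $3+8$. So
\begin{equation}\label{degree}
K_{Y_0}^4=27,\qquad h^0(-K_{Y_0})=11.
\end{equation}
Neither $\cO_{Y_0}$ nor $-K_{Y_0}$ has higher cohomology. It follows that all small deformations of $Y_0$ are Gorenstein Fano varieties with the invariants \eqref{degree}.

For a smooth Fano fourfold $Y$, let $\sT(Y)\subset H^4(Y,\Q)$ be the orthogonal complement of the Hodge classes. By the \emph{discriminant} of a rational quadratic space we mean its Gram determinant modulo squares.

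\begin{thm}\label{precise}
The deformation space of $Y_0$ is smooth of dimension 28. A general deformation $Y$ is a smooth Fano fourfold, with the following properties.
\begin{itemize}
\item[(i)] $\Pic Y=\Z\cdot K_Y$, $K_Y^4=27$, $h^0(-K_Y)=11$ and $h^1(T_Y)=28$.
\item[(ii)] $b_3(Y)=0$, $h^{3,1}(Y)=1$ and $h^{2,2}(Y)=33$.
\item[(iii)] The period map of $H^4$ has rank at least 20 at $Y$.
\item[(iv)] If $Y$ is very general then $\dim\sT(Y)\ge22$, and in case of equality $\sT(Y)$ has discriminant 11. In either case $\sT(Y)$ is not isomorphic, up to Tate twist, to a rational Hodge substructure of the cohomology of a projective K3 surface, a cubic fourfold or a Gushel--Mukai fourfold.
\end{itemize}
\end{thm}

Theorem \ref{main} is contained in (i) and (ii).

\section{Pfaffian singularities and deformations}\label{deformations}

\subsection{The twelve special points}

Choose coordinates $x_1,x_2,y_1,y_2$ on $\C^4$ so that an element of order 3 in $S_3$ multiplies $x_i$ by $\zeta$ and $y_i$ by $\zeta^{-1}$, and $\tau$ exchanges $x_i$ with $y_i$. By Weyl's theorem the ring of invariants $R$ is generated by the polarised power sums of degrees 2 and 3, that is by
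$$q_0=x_1y_1,\quad q_1=x_1y_2+x_2y_1,\quad q_2=x_2y_2,\qquad
p_i=x_1^{3-i}x_2^i+y_1^{3-i}y_2^i\quad(0\le i\le3).$$
Now treat the $q_i$ and $p_i$ as coordinates on $\C^7$ of degrees 2 and 3, and let $u$ be a parameter of degree 4. Let $W_u\subset\C^7$ be defined by the five $4\times4$ Pfaffians $F_1^u,\ldots,F_5^u$ of the skew matrix
\begin{equation}\label{matrix}
\begin{pmatrix}
0&z&p_0&p_1&p_2\\
&0&p_1&p_2&p_3\\
&&0&q_0&q_1\\
&&&0&q_2\\
&&&&0
\end{pmatrix},\qquad z=q_1^2-4q_0q_2+u.
\end{equation}
If we put $\mathbf a=(p_0,p_1,p_2)$, $\mathbf b=(p_1,p_2,p_3)$ and $\mathbf n=(q_2,-q_1,q_0)$, these equations read
\begin{equation}\label{equations}
\mathbf a\cdot\mathbf n=\mathbf b\cdot\mathbf n=0,\qquad \mathbf a\times\mathbf b=z\,\mathbf n.
\end{equation}
Their degrees $d_j$ are $5,5,6,6,6$. It is well known that $\C^4/S_3$ can be smoothed, by a Calogero--Moser space \cite{Wi}. We need the following explicit version.

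\begin{lem}\label{local}
We have $W_0=\Spec R$, and $W_u$ is a smooth fourfold for $u\ne0$.
\end{lem}
\begin{proof}
Let $W\subset\C^8$ be the total space, with coordinates $(q,p,z)$. Where $\mathbf n\ne0$, the first two equations in \eqref{equations} are independent linear conditions on $p$. They force $\mathbf a\times\mathbf b$ to be a multiple of $\mathbf n$, so the other equations just determine $z$. This part of $W$ is therefore a rank 2 vector bundle over $\C^3\setminus\{0\}$. Its complement has dimension 3. Where $z\ne0$, the scheme $W$ is the graph of $\mathbf n=\mathbf a\times\mathbf b/z$. Hence $W$ is a smooth fivefold wherever $u\neq0$. As $u$ is weighted homogeneous, Euler's identity shows that $W_u$ is smooth for $u\ne0$.

The same description shows that $W_0$ has codimension 3 in $\C^7$. So it has the Buchsbaum--Eisenbud resolution \cite{BE}, and its Hilbert series is
$$\frac{1-2t^5-3t^6+3t^8+2t^9-t^{14}}{(1-t^2)^3(1-t^3)^4}
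=\frac16\left(\frac1{(1-t)^4}+\frac3{(1-t^2)^2}+\frac2{(1+t+t^2)^2}\right).$$
The right hand side is the Molien series of $R$. Our seven invariants satisfy \eqref{equations} with $z=q_1^2-4q_0q_2=(x_1y_2-x_2y_1)^2$, so $\C[W_0]$ surjects onto $R$, and the two are equal.
\end{proof}

\subsection{Global deformations}

Let $\cT^i=\mathcal{E}xt^i(\mathbb L_{Y_0},\cO_{Y_0})$, where $\mathbb L_{Y_0}$ is the cotangent complex. Let $N\cong T_P$ be the normal bundle of the diagonal in $Z$, so that $(\det N)^2\cong\cO_P(6)$.

\begin{lem}\label{T1}
We have $\cT^1\cong\nu_*(\det N)^2$ and $\cT^2=0$.
\end{lem}
\begin{proof}
Away from $\Pi$ we have hypersurface singularities, so $\cT^2=0$. Moreover $\cT^1$ is the line bundle on $\Sigma$ dual to the line spanned by the quadratic equation of the normal cone $N/{\pm1}$. That line is
$$\ker\big(\Sym^2\Sym^2N^\vee\to\Sym^4N^\vee\big)=(\det N^\vee)^2.$$

At a point of $\Pi$ we work with $R=\C[q,p]/I$. Herzog \cite{He} proved that a height 3 Gorenstein ideal in a regular local ring, if it is generically a complete intersection, has Cohen--Macaulay conormal module. So $I/I^2$ is a maximal Cohen--Macaulay module over the Gorenstein ring $R$. This gives $\cT^2=\Ext^1_R(I/I^2,R)=0$, and shows that $\Hom(I,R)$ has depth 4. The module $\Der R$ also has depth 4, since it consists of the invariant vector fields on $\C^4$. The exact sequence
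\begin{equation}\label{normal}
0\To\Der R\To R^7\To\Hom(I,R)\To\cT^1\To0
\end{equation}
now shows that $\cT^1$ has depth at least 2 at the points of $\Pi$. So does $\nu_*(\det N)^2$, and the isomorphism between them extends across $\Pi$.
\end{proof}

The same proof applies to $\Spec R$ with its grading. There $\cT^1$ is the module of polynomial functions on the plane $(\C^4)^\tau$, times a generator of degree $-4$. The image of $R^7$ in \eqref{normal} lies in degrees $\ge-3$. Consequently:

\begin{lem}\label{lowest}
The module $\Hom(I,R)$ lies in degrees $\ge-4$. Its part of degree $-4$ is spanned by the homomorphism $F_j^0\mapsto\partial_uF^u_j$, whose class in $\cT^1$ is a nonzero constant function on $(\C^4)^\tau$.\qed
\end{lem}

Since $G$ acts freely in codimension 1, we have $H^i(\cT^0)=H^i(Z,T_Z)^G$. This vanishes for all $i$; for $i=0$ we use $\mathfrak{sl}_3^A=0$. Also $H^1(P,\cO(6))=0$. The local-to-global spectral sequence therefore gives
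\begin{equation}\label{exts}
\Ext^0(\mathbb L_{Y_0},\cO)=0,\qquad \Ext^1(\mathbb L_{Y_0},\cO)=H^0(P,\cO(6)),\qquad \Ext^2(\mathbb L_{Y_0},\cO)=0.
\end{equation}
So $Y_0$ has a universal deformation $\{Y_b\}_{b\in B}$, whose base is a small ball
$$B\subset H^0(P,\cO(6))\cong\C^{28}.$$
The finite group $\operatorname{Aut}Y_0$ acts on this family, and we choose the coordinates on $B$ so that its action is linear.

By \eqref{exts}, the stack of Gorenstein Fano varieties is smooth of dimension 28 at $Y_0$, with finite stabiliser. These are open conditions. So if $Y=Y_b$ is smooth then $h^0(T_Y)=0$ and $h^1(T_Y)=28$. The higher cohomology of $T_Y$ is zero by Nakano vanishing, so
\begin{equation}\label{chiT}
\chi(T_Y)=-28.
\end{equation}

\section{Smoothing}\label{smoothing}

Call a sextic $s\in H^0(P,\cO(6))$ \emph{good} if its zero locus is a smooth curve disjoint from $\Pi$. The good sextics form a nonempty Zariski-open set.

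\begin{prop}\label{smooth}
Let $s$ be good. Then $Y_{ts'}$ is smooth for all $s'$ close to $s$ and all small $t\ne0$.
\end{prop}

We first recall the normal form at an ordinary point of $\Sigma$. Take a deformation of $A_1\times\C^2$ with parameters $(t,\mu)$, which is constant along $t=0$. By the Morse lemma with parameters it can be written as
\begin{equation}\label{morse}
z_1^2+z_2^2+z_3^2=t\,g(w,t,\mu),\qquad w\in\C^2,
\end{equation}
where $g(w,0,\mu)\in\cT^1$ is the Kodaira--Spencer class of the $t$ direction. If $g(w,0,0)$ is nonzero at $w=0$, or has nonzero differential there, then all nearby fibres with $t\ne0$ are smooth.

\begin{proof}[Proof of Proposition \ref{smooth}]
Suppose not. Then there are singular points $y_k\in Y_{t_ks_k}$ with $0\ne t_k\to0$ and $s_k\to s$, and we may assume that they converge to a point of $\Sigma$. By \eqref{morse} this point lies in $\Pi$. We will zoom in on it using the grading.

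Embed the family locally in $\C^7\times B$. By flatness it is cut out by five holomorphic functions $F_j(x,b)$ with $F_j(x,0)=F_j^0(x)$. Their derivatives in the direction $s'$ define a local section of $\Hom(I,R)$. Since $I$ is generated in degrees $\ge5>d_j-4$, Lemma \ref{lowest} gives
$$F_j(x,ts')=F_j^0(x)+t\Big(\kappa(s')\,\partial_uF_j^u(x)+\text{terms of degree}>d_j-4\Big)+O(t^2).$$
Here $\kappa(s')$ is, up to a nonzero constant, the value of $s'$ at our point of $\Pi$. In particular $\kappa(s)\ne0$. Let $\lambda\cdot x$ denote the weighted scaling of $\C^7$, and set
$$\widetilde F_j(x,u,\lambda,s')=\lambda^{-d_j}F_j(\lambda\cdot x,\ \lambda^4us').$$
The terms in $t^2$ are multiplied by at least $\lambda^{8-d_j}$, and $d_j\le6$. So $\widetilde F_j$ extends holomorphically over $\lambda=0$, with
\begin{equation}\label{limits}
\widetilde F_j\big|_{\lambda=0}=F_j^{\kappa(s')u},\qquad \widetilde F_j\big|_{u=0}=F_j^0.
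\end{equation}

Choose $\lambda_k>0$ so that $(x_k,u_k)=(\lambda_k^{-1}\cdot y_k,\,\lambda_k^{-4}t_k)$ has norm 1. Then $\lambda_k\to0$. Passing to a subsequence, $(x_k,u_k)$ converges to some $(x,u)\ne0$ with $x\in W_{\kappa(s)u}$. Since $y_k$ is a singular point of a space of pure dimension 4, the Jacobian $(\partial\widetilde F_j/\partial x)$ has rank less than 3 at $(x_k,u_k,\lambda_k,s_k)$. So $x$ is a singular point of $W_{\kappa(s)u}$. By Lemma \ref{local} we must have $u=0$. Hence $x\neq0$, and $W_0$ has an $A_1\times\C^2$ singularity at $x$.

Three of the $F_j^0$ generate the ideal of $W_0$ at $x$. The corresponding three $\widetilde F_j$ define a deformation of this germ. By \eqref{limits} it is constant along $u=0$, and by Lemma \ref{lowest} its Kodaira--Spencer class in the $u$ direction is nonzero at $x$. So \eqref{morse} shows that these three functions have independent differentials at $(x_k,u_k,\lambda_k,s_k)$ for large $k$. This is a contradiction.
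\end{proof}

\section{Hodge numbers}\label{numbers}

Fix a good sextic $s$ with zero locus $C$, and let $f\colon\cY\to\Delta$ be the family $Y_t:=Y_{ts}$ over a small disc. Write $Y$ for a smooth fibre and $M$ for the monodromy. Let $S\to P$ be the double cover branched over $C$. It is a K3 surface. The anti-invariant part $\cL$ of the pushforward of $\Q_S$ has cohomology only in degree 2, where
$$H^2(P,\cL)=H^2_{\mathrm{prim}}(S,\Q)\cong\Q^{21}.$$

\subsection{Vanishing cycles}

Let $\psi$ be the complex of nearby cycles of $\Q[4]$. It is a self-dual perverse sheaf on $Y_0$, with $\mathbb H^i(Y_0,\psi)=H^{4+i}(Y,\Q)$.

\begin{lem}\label{factors}
The composition factors of $\psi$ are one copy of $\Q_{Y_0}[4]$, one copy of $\nu_*\cL[2]$, and skyscraper sheaves supported on $\Pi$. The monodromy acts on the first two by $+1$ and $-1$ respectively.
\end{lem}
\begin{proof}
Since $Y_0$ is a rational homology manifold, $\Q_{Y_0}[4]$ is a simple perverse sheaf. So the specialisation map $\Q_{Y_0}[4]\to\psi$ is injective, and its cokernel is the sheaf of vanishing cycles. We compute this away from $\Pi$ using \eqref{morse}.

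At a point of $P\setminus(C\cup\Pi)$ the Milnor fibre is homotopy equivalent to a 2-sphere. At a point of $C$ we can take $g$ as the coordinate $w_1$. Then the Milnor fibre is the graph of $w_1=\sum z_i^2/t$ over a star-shaped domain, so it is contractible. A loop in $t$, or in $w_1$, acts on the sphere $\sum z_i^2=tw_1$ by the antipodal map, which has degree $-1$. As $H_1(P\setminus(C\cup\Pi),\Z)$ is generated by a meridian of $C$, the vanishing cycles away from $\Pi$ are $\nu_*\cL[2]$. This perverse sheaf is simple on $Y_0$, and the lemma follows.
\end{proof}

All factors but the first have hypercohomology only in degree 0. So the specialisation map $H^k(Y_0,\Q)\to H^k(Y,\Q)$ is an isomorphism for $k\le3$ and is injective for $k=4$. In particular
$$b_2(Y)=1,\qquad b_3(Y)=0.$$
Thus $\Pic Y\cong\Z$. It is generated by $K_Y$, because 27 has no nontrivial fourth power as a factor. This completes the proof of Theorem \ref{precise}(i).

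By Saito \cite{Sa}, $\psi$ underlies a mixed Hodge module whose hypercohomology is the limit mixed Hodge structure. The factor $\nu_*\cL[2]$ underlies a pure subquotient. This comes from a variation of Hodge structure of rank one, of some type $(m,m)$. So $H^2_{\mathrm{prim}}(S,\Q)(-m)$ is a subquotient of the limit. The Hodge filtration of the limit has graded pieces of the same dimensions as that of $H^4(Y)$, and $h^{4,0}(Y)=0$. This forces $m=1$, and we obtain the following.

\begin{lem}\label{limit}
The limit mixed Hodge structure on $H^4(Y,\Q)$ has a subquotient $H^2_{\mathrm{prim}}(S,\Q)(-1)$ on which $M$ acts by $-1$. In particular $h^{1,3}(Y)\ge1$.\qed
\end{lem}

\subsection{A class which does not stay algebraic}

Recall the class $\alpha=(h_1-h_2)^2$ from \eqref{cohomology}. We use the same letter for its image in $H^4(Y,\Q)$.

\begin{prop}\label{alpha}
For small $t\neq0$, the space $H^{1,3}(Y_t)$ is spanned by the $(1,3)$-component of $\alpha$. Hence $h^{1,3}(Y_t)=1$, and $\alpha$ is not a Hodge class on $Y_t$.
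\end{prop}
\begin{proof}
Let $X$ be a complex space with $H^{>0}(\cO_X)=0$. The map from the constant sheaf $\C$ to the two-term complex $[\cO_X\to\Omega^1_X]$ induces
$$\epsilon\colon H^4(X,\C)\To H^3(X,\Omega_X^1).$$
This is functorial in $X$, and for $X=Y_t$ it is the projection to $H^{1,3}$. We first show that $H^3(Y_0,\Omega^1_{Y_0})$ is a line spanned by $\epsilon(\alpha)$.

Let $\Omega^{[p]}$ be the sheaf on $Y_0$ of $G$-invariant $p$-forms on $Z$. The complex $\Omega^{[\bullet]}$ resolves $\C$, and $H^q(\Omega^{[p]})=0$ for $p\ne q$. Along the diagonal, $\tau$ splits $T_Z$ as $T_P\oplus N$. Restricting 2-forms to $N$ gives a map
$$r\colon\Omega^{[2]}\To\nu_*\det N^\vee\cong\nu_*K_P.$$
The differential of an invariant function vanishes on $N$. So $r\circ d\colon\Omega^{[1]}\to\nu_*K_P$ is $\cO$-linear and kills the image of $\Omega^1_{Y_0}$.

At an ordinary point of $\Sigma$, take coordinates on $Z$ in which $\tau$ is diagonal, and let $v_1,v_2$ be the two anti-invariant ones. The cokernel $\mathcal Q$ of $\Omega^1_{Y_0}\to\Omega^{[1]}$ is generated by $v_1dv_2-v_2dv_1$ and is annihilated by all $v_iv_j$. So $r\circ d\colon\mathcal Q\to\nu_*K_P$ is an isomorphism outside the finite set $\Pi$. The kernel of $\Omega^1_{Y_0}\to\Omega^{[1]}$ is supported on the surface $\Sigma$ and does not affect $H^3$. Therefore
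$$H^3(Y_0,\Omega^1_{Y_0})\cong H^2(\mathcal Q)\cong H^2(P,K_P)\cong\C.$$

Both $[\cO\to\Omega^1_{Y_0}]$ and $\Omega^{[\bullet]}$ map to the complex
$$\big[\,\cO\To\Omega^{[1]}\xrightarrow{\,r\circ d\,}\nu_*K_P\,\big],$$
compatibly with the maps from $\C$. The fourth hypercohomology of this complex is $H^2(P,K_P)$. The image there of $\epsilon(\alpha)$ is $r(\alpha)$, where we view $\alpha$ in $H^2(\Omega^{[2]})$. On the diagonal, $h_1-h_2\in H^1(\Omega^1_Z)$ becomes a nonzero multiple of the hyperplane class in $H^1(N^\vee)\cong H^1(\Omega^1_P)$. Its square $r(\alpha)$ is nonzero, so $\epsilon(\alpha)\ne0$.

Now put $\Omega=\Omega^1_{\cY/\Delta}$ and $\cR=R^3f_*\Omega$. The kernel of $t\colon\Omega\to t\Omega$ is supported on $\Sigma$, so $\cR\to R^3f_*(t\Omega)$ is onto. The sequence $0\to t\Omega\to\Omega\to\Omega^1_{Y_0}\to0$ then shows that $\cR/t\cR$ injects into $H^3(Y_0,\Omega^1_{Y_0})$. The class $\alpha\in H^4(Y_0)=H^4(\cY)$ defines a section $\epsilon(\alpha)$ of $\cR$. By the above and Nakayama's lemma, this section generates $\cR$ near $0$. The fibre of $\cR$ at $t\ne0$ is $H^{1,3}(Y_t)$, which proves the first claim. The second follows from Lemma \ref{limit}.
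\end{proof}

\subsection{Chern numbers}

We now know that $\chi(\Omega_Y^1)=-2$. On a Fano fourfold, Riemann--Roch gives
\begin{align*}
\chi(-K_Y)&=1+\tfrac1{12}(2c_1^4+c_1^2c_2),\\
\chi(T_Y)-\chi(\Omega^1_Y)&=\tfrac1{12}(2c_1^4-5c_1^2c_2+6c_1c_3),\\
\chi(\Omega^1_Y)&=4-\tfrac1{12}(c_1c_3+2c_4),\\
720&=-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4.
\end{align*}
Substituting \eqref{degree} and \eqref{chiT} and solving in turn, we find
\begin{equation}\label{chern}
c_1^2c_2=66,\qquad c_1c_3=-6,\qquad c_4=39,\qquad c_2^2=176.
\end{equation}
Hence $b_4(Y)=35$ and $h^{2,2}(Y)=33$. This proves Theorem \ref{precise}(ii), and so Theorem \ref{main}. It also shows that the number of skyscraper factors in Lemma \ref{factors} is
\begin{equation}\label{twelve}
35-2-21=12.
\end{equation}

\begin{rem}
Here is a consistency check. Give $q_i$ weight $2-2i$ and $p_i$ weight $3-2i$. This $\C^*$ action has three fixed points on $W_u$ for $u\neq0$, so $W_u$ has Euler characteristic 3. That is the value predicted by Lemma \ref{factors} with one skyscraper at each point of $\Pi$, in agreement with \eqref{twelve}.
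\end{rem}

\section{The transcendental part}\label{transcendental}

Over the connected open subset of $B$ where $Y_b$ is smooth, consider the local system of classes in $H^4(Y_b,\Q)$ which are Hodge and remain so under all parallel transport. Let $\sT$ be its orthogonal complement. It is a direct summand of $H^4$, it is preserved by $\operatorname{Aut}Y_0$, and its very general fibre is $\sT(Y_b)$.

For a very general sextic, $H^2_{\mathrm{prim}}(S,\Q)$ is a simple Hodge structure. The limit of $\sT^\perp$ has type $(2,2)$, so the subquotient in Lemma \ref{limit} must occur in the limit of $\sT$. Thus
\begin{equation}\label{eigenspace}
\text{the eigenvalue $-1$ of $M$ on $\sT$ has multiplicity at least 21.}
\end{equation}
The space of good sextics is connected, so by Proposition \ref{smooth} their monodromy loops are all freely homotopic. Hence \eqref{eigenspace} holds for every good sextic.

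\subsection{A symmetric smoothing}

The normaliser of $A$ in $\PGL_3$ is the Hessian group $A\rtimes\SL_2(\mathbb F_3)$. It preserves the smooth sextic curve defined by
$$s=X_0^6+X_1^6+X_2^6-10\big(X_0^3X_1^3+X_0^3X_2^3+X_1^3X_2^3\big);$$
see \cite{AD}. Its commutator subgroup $\Gamma=A\rtimes Q_8$ therefore fixes $s$ as a section of $(\det N)^2$. The group $Q_8$ permutes the four subgroups of order 3 in $A$ transitively, so $\Gamma$ is transitive on $\Pi$. Since $s(1,0,0)\ne0$, the sextic $s$ is good.

The diagonal action of $\Gamma$ on $Z$ normalises $G$. So $\Gamma$ acts on $Y_0$, and on each fibre of the family $Y_t=Y_{ts}$. In this subsection we use this family.

\begin{lem}\label{decomposition}
There is an orthogonal decomposition, preserved by $M$,
$$H^4(Y,\Q)=H^4(Y_0,\Q)\ \oplus\ \Lambda\ \oplus\ \bigoplus_{x\in\Pi}E_x.$$
Here $\dim\Lambda=21$, $M$ acts on $\Lambda$ by $-1$, and the $E_x$ are lines which are permuted transitively by $\Gamma$.
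\end{lem}
\begin{proof}
By \eqref{twelve} and symmetry, $\psi$ has exactly one skyscraper factor at each point of $\Pi$. So its composition factors are self-dual and pairwise non-isomorphic. Let $F\subset\psi$ be a simple subobject. Dualising gives a surjection $\psi\to F$. The composite $F\to F$ is nonzero, since otherwise $F$ would occur twice. So $F$ splits off, with self-dual complement. By induction $\psi$ is the orthogonal direct sum of its factors. Now take hypercohomology.
\end{proof}

Next we intersect $\alpha$ with the Chern classes of $Y$. Computing on $Z$ and dividing by 18 gives $\alpha^2=\frac13$ and $\alpha\cdot c_1^2=-1$. The restriction of $\alpha$ to $\Sigma$ is zero, so $\alpha$ comes from $H^4_c(Y_0\setminus\Sigma)$. The family is differentiably trivial near a compact subset of $Y_0\setminus\Sigma$, so we can compute $\alpha\cdot c_2$ on $Z$ too:
$$\alpha\cdot c_2=\tfrac1{18}(h_1-h_2)^2(3h_1^2+9h_1h_2+3h_2^2)=-\tfrac23.$$
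With \eqref{chern}, the Gram matrix of $(c_1^2,c_2,\alpha)$ is
\begin{equation}\label{gram}
\begin{pmatrix}27&66&-1\\66&176&-\frac23\\-1&-\frac23&\frac13\end{pmatrix}.
\end{equation}
Its determinant is $32$. The Gram determinant of $(c_1^2,c_2)$ is $396=6^2\cdot11$, and that of $(c_1^2,\alpha)$ is $8$.

\begin{prop}\label{eleven}
The space $\sT$ contains a 22-dimensional subspace of discriminant 11.
\end{prop}
\begin{proof}
Let $J\subset H^4(Y,\Q)$ be the subspace fixed by both $\Gamma$ and $M$. The $\Gamma$-invariants in $\bigoplus E_x$ have dimension at most one, so $\dim J\le3$. By \eqref{gram} the three invariant classes $c_1^2,c_2,\alpha$ are independent, so they are a basis of $J$. In particular $\bigoplus E_x$ contains a nonzero invariant vector, and $M$ acts trivially on every $E_x$. Hence $M^2=1$ and $\Lambda=\ker(M+1)$. By \eqref{eigenspace} we have $\Lambda\subset\sT$.

Let $v$ be the orthogonal projection of $\alpha$ to $\sT$. It lies in $J$, and it is nonzero by Proposition \ref{alpha}. It is orthogonal to $c_1^2$ and $c_2$, since these lie in $\sT^\perp$. So modulo squares
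$$v^2\equiv 32/396\equiv22.$$

By Poincar\'e duality and the Hodge--Riemann relations, $H^4(Y,\Z)$ modulo torsion is unimodular of signature $(33,2)$, so it has discriminant 1. The space $H^4(Y_0,\Q)$ has discriminant $8\equiv2$. The twelve lines $E_x$ are isometric, so their sum has discriminant 1. Therefore $\Lambda$ has discriminant 2, and $\Lambda\oplus\Q v\subset\sT$ has discriminant $44\equiv11$.
\end{proof}

\subsection{Periods}

We can now finish the proof of Theorem \ref{precise}.

For (iii), blow up $B$ at the origin, and let $U$ be the set of good sextics in the exceptional divisor. The monodromy $M$ around $U$ has order 2. So after locally taking a double cover branched along $U$, the period map extends holomorphically over $U$, and its values there are the limit Hodge structures \cite{Sc}. By Lemma \ref{limit}, along $U$ the line $H^{3,1}$ lies in $\ker(M+1)\cong H^2_{\mathrm{prim}}(S)(-1)$. By the local Torelli theorem for K3 surfaces, the period map restricted to $U$ has generic rank 19.

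Suppose that the whole period map had generic rank 19. By the constant rank theorem, near a general point of $U$ it would have the same image as its restriction to $U$. Then $H^{3,1}(Y)$ would lie in $\ker(M+1)$, and so be orthogonal to $\alpha$. This contradicts Proposition \ref{alpha}.

The first sentence of (iv) follows from Proposition \ref{eleven}. For the second, recall that $\sT(Y)$ contains no nonzero Hodge classes. The transcendental part of a projective K3 surface has dimension at most 21. For a cubic or Gushel--Mukai fourfold it lies in the vanishing cohomology, which has dimension 22 and discriminant 3 or 4 respectively \cite{Ha,DIM}. So we need only consider the case $\dim\sT=22$.

In this case the period domain of $\sT$ has dimension 20, and by (iii) the periods of $Y$ fill an open subset of it. The very general $\sT(Y)$ then has only scalar endomorphisms, so any Hodge isomorphism with one of the two spaces above multiplies the intersection form by a constant. In even dimension this does not change the discriminant. But 11 is not equal to 3 or 4 modulo squares. \qed

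\begin{rem}\label{DV}
We have not proved that $\dim\sT=22$, though we believe it. The number 11 is the discriminant of the primitive second cohomology of a Debarre--Voisin fourfold \cite{DV}, and those fourfolds also have a degeneration governed by K3 surfaces of degree 2 \cite{DHOV}. So we expect $Y$ to determine a Debarre--Voisin fourfold, with an 8-dimensional family of $Y$s giving the same one. We also expect $D^b(Y)$ to consist of a K3 category and $39-24=15$ exceptional objects.
\end{rem}

\begin{thebibliography}{BGMM}

\bibitem[AD]{AD}
\textit{M.~Artebani} and \textit{I.~Dolgachev},
The Hesse pencil of plane cubic curves,
Enseign. Math. \textbf{55} (2009), 235--273.

\bibitem[BFMT]{BFMT}
\textit{M.~Bernardara}, \textit{E.~Fatighenti}, \textit{L.~Manivel} and \textit{F.~Tanturri},
Fano fourfolds of K3 type, \textsf{arXiv:2111.13030}.

\bibitem[BGMM]{BGMM}
\textit{V.~Bertini}, \textit{A.~Grossi}, \textit{M.~Mauri} and \textit{E.~Mazzon},
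Terminalizations of quotients of compact hyperk\"ahler manifolds by induced symplectic automorphisms, \textsf{arXiv:2401.13632}.

\bibitem[BE]{BE}
\textit{D.~Buchsbaum} and \textit{D.~Eisenbud},
Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3,
Amer. J. Math. \textbf{99} (1977), 447--485.

\bibitem[DHOV]{DHOV}
\textit{O.~Debarre}, \textit{F.~Han}, \textit{K.~O'Grady} and \textit{C.~Voisin},
Hilbert squares of K3 surfaces and Debarre--Voisin varieties, \textsf{arXiv:1901.04032}.

\bibitem[DIM]{DIM}
\textit{O.~Debarre}, \textit{A.~Iliev} and \textit{L.~Manivel},
Special prime Fano fourfolds of degree 10 and index 2, \textsf{arXiv:1302.1398}.

\bibitem[DV]{DV}
\textit{O.~Debarre} and \textit{C.~Voisin},
Hyper-K\"ahler fourfolds and Grassmann geometry,
J. Reine Angew. Math. \textbf{649} (2010), 63--87. \textsf{arXiv:0904.3974}.

\bibitem[Fa]{Fa}
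\textit{E.~Fatighenti},
Topics on Fano varieties of K3 type, \textsf{arXiv:2206.06204}.

\bibitem[Fr]{Fr}
\textit{A.~Frassineti},
Prime Fano fourfolds in classical and generalized Grassmannians, \textsf{arXiv:2609.09310}.

\bibitem[Ha]{Ha}
\textit{B.~Hassett},
Special cubic fourfolds,
Compositio Math. \textbf{120} (2000), 1--23.

\bibitem[He]{He}
\textit{J.~Herzog},
Ein Cohen-Macaulay-Kriterium mit Anwendungen auf den Konormalenmodul und den Differentialmodul,
Math. Z. \textbf{163} (1978), 149--162.

\bibitem[K\"u]{Ku}
\textit{O.~K\"uchle},
On Fano 4-folds of index 1 and homogeneous vector bundles over Grassmannians,
Math. Z. \textbf{218} (1995), 563--575.

\bibitem[OR]{OR}
\textit{J.~C.~Ottem} and \textit{J.~V.~Rennemo},
Fano varieties with torsion in the third cohomology group, \textsf{arXiv:2309.10793}.

\bibitem[Qu]{Qu}
\textit{M.~I.~Qureshi},
Smooth Fano four folds in Gorenstein formats, \textsf{arXiv:2107.03710}.

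\bibitem[Sa]{Sa}
\textit{M.~Saito},
Mixed Hodge modules,
Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem[Sc]{Sc}
\textit{W.~Schmid},
Variation of Hodge structure: the singularities of the period mapping,
Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Wi]{Wi}
\textit{G.~Wilson},
Collisions of Calogero--Moser particles and an adelic Grassmannian,
Invent. Math. \textbf{133} (1998), 1--41.

\end{thebibliography}
\end{document}
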